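\documentclass[12pt,a4paper,parskip=half]{scrartcl}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{kor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{ddd}[theorem]{Definition}
\newtheorem{ex}[theorem]{Example}
\newtheorem{rem}[theorem]{Remark}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\bV}{\mathbf{V}}
\newcommand{\QW}{\mathrm{QW}}
\newcommand{\GW}{\mathrm{GW}}
\newcommand{\UK}{\mathrm{UK}}
\newcommand{\Kt}{K^{\mathrm{top}}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\ind}{\mathrm{ind}}
\newcommand{\per}{\mathrm{per}}
\newcommand{\Sh}{\mathrm{Sh}}
\newcommand{\St}{\mathrm{St}}
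\title{A coarse classification of quantum walks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We classify the unitary operators of finite propagation on $\Z^d$, also called quantum walks, up to stabilization and circuits of finite depth. The classifying group is $\Z$ for $d=1$, is cyclic of order $2^{d/2-2}$ for even $d\ge 4$, and is trivial otherwise. It follows that all paraunitary matrices in $d$ variables factor stably into constant unitaries and delays if and only if $d\le 5$ or $d$ is odd. We also classify strictly local projections. The proof compares coarse homology theories built from one category of controlled objects.
\end{abstract}

\tableofcontents

\section{Introduction}

In this paper we determine, in every dimension, which local unitary evolutions of a particle on a lattice can be assembled from local gates.

Let $H=\bigoplus_{x\in\Z^d}H_x$ be a Hilbert sum of finite-dimensional Hilbert spaces. A \emph{quantum walk} on $H$ is a unitary $U$ of finite propagation. This means that the matrix entry $U_{xy}$ vanishes whenever $|x-y|$ exceeds some fixed bound. A \emph{layer} is a walk which is block diagonal for a partition of $\Z^d$ into sets of uniformly bounded diameter, and a \emph{circuit} is a finite product of layers. Two walks $U,U'$ are \emph{stably equivalent} if $U\oplus U'^{-1}\oplus\id_Z$ is a circuit for some $Z=\bigoplus_xZ_x$ of the same kind. The stable equivalence classes form an abelian group $\QW(\Z^d)$.

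For $d=1$ this group is $\Z$, by work of Kitaev \cite{Ki} and Gross, Nesme, Vogts and Werner \cite{GNVW}; see also \cite{CGW}. In higher dimensions the problem contains two further questions.

The first comes from the theory of filter banks. A translation invariant walk is a unitary matrix over $R_d:=\C[z_1^{\pm1},\dots,z_d^{\pm1}]$, where $z_j^*=z_j^{-1}$. Such matrices are called \emph{paraunitary}. For $d=1$ each of them is a product of constant unitaries and \emph{delays}, i.e., diagonal matrices of monomials \cite{Va}. For $d=2$ this fails if the size of the matrix is kept fixed \cite{VL}. One therefore asks for a stable factorization. We call a paraunitary matrix \emph{stably factorable} if it becomes such a product after regarding it as invariant under a sublattice $N\Z^d$ and adding an identity matrix.

The second question asks whether the range of a projection of finite propagation has an orthonormal basis of uniformly compactly supported vectors (Wannier functions). Sathe, Harper and Roy \cite{SHR} proved this for $d=1$, and under additional hypotheses for $d>1$. Without orthonormality the translation invariant question is one of algebraic $K$-theory, and was treated by Read \cite{Re}.

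To our knowledge, none of these problems had been solved in general dimension, even stably. Our main theorem is:

\begin{theorem}[Theorem \ref{main}]\label{introA}
We have
$$\QW(\Z^d)\cong\begin{cases}\Z&d=1,\\ \Z/2^{d/2-2}&d\ge4\text{ even},\\0&\text{otherwise.}\end{cases}$$
Every class contains a translation invariant walk.
\end{theorem}

Thus the first nontrivial groups beyond dimension one are $\QW(\Z^6)\cong\Z/2$ and $\QW(\Z^8)\cong\Z/4$. For the two questions above we obtain the following answers.

\begin{theorem}[Corollary \ref{factor}]
All paraunitary matrices in $d$ variables are stably factorable if and only if $d\le5$ or $d$ is odd.
\end{theorem}

\begin{theorem}[Theorem \ref{proj}]\label{introC}
The Grothendieck group of self-adjoint projections over $R_d$, taken up to partial isometries over $R_d$, is
$$\Z\oplus\bigoplus_{k\ge2}\big(\Z/2^{k-1}\big)^{\binom{d}{2k+1}}\ .$$
\end{theorem}

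So for $d\le4$ a translation invariant projection of finite propagation acquires a compactly supported orthonormal basis once an identity matrix is added to it. For $d\ge5$ this is false. An explicit counterexample is described in Example \ref{dirac}.

Our starting point is the construction of Bunke and Cisinski \cite{BC}. They apply a universal localizing invariant $\UK$ to categories of controlled objects and show that the result is a coarse homology theory. Their argument needs little from the invariant beyond its behaviour on Karoubi filtrations and flasque categories. Hence one category of controlled objects gives several theories, which can be compared with each other. We use algebraic $K$-theory, $L$-theory and topological $K$-theory. None of them detects the walks above. What detects them is the failure of the signature map from $L$-theory to topological $K$-theory to be surjective.

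In Section \ref{forms} we prove the main new ingredient, a cancellation theorem for positive definite forms (Theorem \ref{cancel}). In Section \ref{controlled} we evaluate the three homology theories on $\Z^d$ and deduce the classification of projections. In Section \ref{walks} we pass from projections to walks.

\begin{rem}
The reduction from walks on $\Z^d$ to projections on $\Z^{d-1}$ adapts arguments of Pedersen \cite{Pe} and of \cite{GNVW,FHH}. The powers of two in the signature map go back to Gelfand--Mi\v{s}\v{c}enko \cite{GM} and Lusztig \cite{Lu}; compare \cite{LN}. Haah \cite{Ha} and Yang \cite{Ya} used $L$-theory to classify Clifford cellular automata, where the coefficients are finite and positivity plays no role. General quantum cellular automata are related to $K$-theory and coarse homology in \cite{JY,Lud}. Our results concern a single particle. We do not claim that the second quantizations of our walks remain nontrivial when interacting gates are allowed.
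\end{rem}

\section{Positive forms in Hilbert categories}\label{forms}

\subsection{Forms and signatures}

\begin{ddd}
A \emph{Hilbert category} is a small category $\bA$ of complex Hilbert spaces and bounded operators which is closed under linear combinations, adjoints and finite orthogonal sums. It has the \emph{Fej\'er--Riesz property} if every endomorphism $g$ satisfying $g\ge\epsilon$ for some $\epsilon>0$ can be written as $b^*b$ for a morphism $b$ of $\bA$.
\end{ddd}

The target of $b$ may differ from its source. We write $\bar\bA$ for the norm completion of $\bA$, and $\Kt_*(\bA)$ for the topological $K$-theory of this $C^*$-category. Classes in $\Kt_1(\bA)$ are represented by automorphisms $D$ in $\bar\bA$. We have $[D]=0$ if and only if $D\oplus\id_Z$ is a product of exponentials for some object $Z$.

By a \emph{form} we mean a unimodular hermitian form in the idempotent completion of $\bA$. It is a triple $F=(H,e,\phi)$, where $e$ is an idempotent on $H$, $\phi=\phi^*=e^*\phi e$, and $\psi\phi=e$ for some $\psi=\psi^*=e\psi e^*$ in $\bA$. We think of $F$ as the form $\langle x,\phi y\rangle$ on $eH$, and we set $-F:=(H,e,-\phi)$. An \emph{isometry} is an isomorphism in the idempotent completion which preserves the forms.

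A self-adjoint projection $P$ on $H$ is regarded as the form $(H,P,P)$, and an object $Z$ as the form $(Z,\id,\id)$. Two projections are isometric exactly if they are related by a partial isometry in $\bA$.

\begin{ddd}
We let $K^+(\bA)$ and $\GW(\bA)$ denote the Grothendieck groups of isometry classes of projections and of forms, respectively. The Witt group $W(\bA)$ is the quotient of $\GW(\bA)$ by the hyperbolic forms.
\end{ddd}

The form $F\oplus-F$ is hyperbolic, and the hyperbolic form on an object $Z$ is isometric to $Z\oplus-Z$. Hence two forms have the same class in $\GW(\bA)$ if and only if they become isometric after adding $Z\oplus-Z$ for some object $Z$.

Over $\bar\bA$, a form $F=(H,e,\phi)$ is isometric to $F_+\oplus-F_-$ for projections $F_\pm$. The class $\nu_0(F):=[F_-]$ in $\Kt_0(\bA)$ is the class of the negative spectral projection of the invertible self-adjoint operator
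\begin{equation}\label{sform}
\phi+(1-e)^*(1-e)\ .
\end{equation}
The \emph{signature}
\begin{equation}\label{sig}
\sigma(F):=[F_+]-[F_-]=[e]-2\nu_0(F)
\end{equation}
defines a homomorphism $\sigma:W(\bA)\to\Kt_0(\bA)$.

Assume that $\bA$ has the Fej\'er--Riesz property. Let $F=(H,e,\phi)$ be a form.

\begin{lem}\label{positive}
If $\phi\ge\epsilon e^*e$ for some $\epsilon>0$, then $F$ is isometric to a projection.
\end{lem}
\begin{proof}
The operator \eqref{sform} is positive and bounded below, so it equals $b^*b$. For $v:=be$ we have $v^*v=\phi$. Therefore $P:=v\psi v^*$ is a projection, and $v$ is an isometry from $F$ to $P$ with inverse $\psi v^*$.
\end{proof}

\subsection{Cancellation of negative summands}

Throughout this subsection $\bA$ is a Hilbert category with the Fej\'er--Riesz property.

A \emph{comparison} is an isometry
$$T=\begin{pmatrix}T_{++}&T_{+-}\\T_{-+}&T_{--}\end{pmatrix}:P'\oplus-Z\to P\oplus-Z\ ,$$
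where $P,P'$ are projections and $Z$ is an object. Its inverse is $JT^*J$, where $J=\mathrm{diag}(1,-1)$. The identities $T_{--}^*T_{--}=1+T_{+-}^*T_{+-}$ and $T_{--}T_{--}^*=1+T_{-+}T_{-+}^*$ show that $T_{--}$ is invertible in $\bar\bA$. We put
$$\delta(T):=[P']-[P]\in K^+(\bA)\ ,\qquad \nu(T):=[T_{--}]\in\Kt_1(\bA)\ .$$
Both invariants are additive under direct sums and change sign under inversion.

\begin{ddd}
We let $N(\bA)\subseteq\Kt_1(\bA)$ be the subgroup of all classes $\nu(T)$, where $T$ is an automorphism of $Y\oplus-Z$ for objects $Y$ and $Z$.
\end{ddd}

\begin{theorem}\label{cancel}
The assignment $\delta(T)\mapsto\nu(T)$ defines an isomorphism
$$\ker\big(K^+(\bA)\to\GW(\bA)\big)\cong\Kt_1(\bA)/N(\bA)\ .$$
It is natural for linear $*$-functors.
\end{theorem}

We prepare the proof by four lemmas. The first is the classical Potapov--Ginzburg transform.

Let $T$ be a comparison.

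\begin{lem}\label{PG}
If $T_{--}$ is invertible in $\bA$, then $\delta(T)=0$.
\end{lem}
\begin{proof}
If $T(x,z)=(y,w)$, then $\|x\|^2+\|w\|^2=\|y\|^2+\|z\|^2$. Since $T_{--}$ is invertible in $\bA$, the equation $T(x,z)=(y,w)$ expresses $(y,z)$ as the image of $(x,w)$ under a morphism of $\bA$. The same holds in the opposite direction because $(T^{-1})_{--}=T_{--}^*$. We get an isometry $P'\oplus Z\cong P\oplus Z$.
\end{proof}

Let $b:Z\to Y$ and $D:Z\to Z$ be morphisms of $\bA$. Assume that $D^*D-b^*b=1$ and that $D$ is invertible in $\bar\bA$.

\begin{lem}\label{complete}
There is a comparison $S:Q\oplus-Z\to Y\oplus-Z$ with $S_{+-}=b$ and $S_{--}=D$.
\end{lem}
\begin{proof}
The column $\iota=(b,D)$ embeds $-Z$ isometrically into $Y\oplus-Z$. Its orthogonal complement is the image of the idempotent $1+\iota\iota^*J$, and consists of the vectors $(y,(bD^{-1})^*y)$. We have
$$(bD^{-1})^*(bD^{-1})=1-(D^{-1})^*D^{-1}\ ,$$
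so $\|bD^{-1}\|<1$. Thus the form on the complement is positive and bounded below. By Lemma \ref{positive} it is isometric to a projection $Q$.
\end{proof}

Let $D$ be an automorphism in $\bar\bA$ with $[D]=0$, and let $\epsilon>0$.

\begin{lem}\label{approx}
There are an object $Z'$ and an automorphism $E$ in $\bA$ such that $\|D\oplus\id_{Z'}-E\|<\epsilon$.
\end{lem}
\begin{proof}
After stabilizing, we may assume that $D=e^{x_1}\cdots e^{x_l}$. Consider the diagonal matrix whose entries are $D$, then $m$ copies of $e^{-x_l/m}$, and so on, ending with $m$ copies of $e^{-x_1/m}$. For large $m$ it lies within $\epsilon/2$ of $D\oplus\id$. The ordered product of its entries is $1$. It is therefore a product of matrices of the shape $\mathrm{diag}(1,\dots,g,g^{-1},\dots,1)$, and by Whitehead's lemma a product of elementary matrices over $\bar\bA$. Approximating their off-diagonal entries by morphisms of $\bA$ gives $E$.
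\end{proof}

Let $T:P'\oplus-Z\to P\oplus-Z$ be a comparison.

\begin{lem}\label{key}
If $\nu(T)=0$, then $\delta(T)=0$.
\end{lem}
\begin{proof}
Adding the identity of $-Z'$ to $T$ does not change $\delta(T)$. By Lemma \ref{approx} we may thus assume that there is an automorphism $E$ of $Z$ in $\bA$ such that
$$a:=\tfrac54(T_{--}-E)$$
has norm less than $1$. Choose $\lambda>0$ with $\lambda^2(1-a^*a)\ge2$. The Fej\'er--Riesz property provides $b:Z\to Y$ with $b^*b=\lambda^2(1-a^*a)-1$. By Lemma \ref{complete} there is a comparison
$$S:Q\oplus-Z\to(Z\oplus Y)\oplus-Z$$
whose restriction to $-Z$ is $z\mapsto(\lambda az,bz,\lambda z)$. Since $S_{--}=\lambda$, Lemma \ref{PG} yields $[Q]=[Z\oplus Y]$.

Let $B$ be the automorphism of $Z\oplus-Z$ given by $B(y,w):=\frac13(5y-4w,\,5w-4y)$. We form the composition
$$P'\oplus Q\oplus-Z\xrightarrow{\ S\ }P'\oplus Z\oplus Y\oplus-Z\xrightarrow{\ T\ }P\oplus Z\oplus Y\oplus-Z\xrightarrow{\ B\ }P\oplus Z\oplus Y\oplus-Z\ ,$$
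where each map is extended by the identity on the summands it does not involve. This is a comparison with lower right block
$$\tfrac13(5\lambda T_{--}-4\lambda a)=\tfrac53\lambda E\ .$$
A second application of Lemma \ref{PG} gives $[P']+[Q]=[P]+[Z\oplus Y]$. Hence $[P']=[P]$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{cancel}]
Every $\delta(T)$ vanishes in $\GW(\bA)$. Conversely, if $[P']-[P]$ vanishes there, then $(P'\oplus Z)\oplus-Z\cong(P\oplus Z)\oplus-Z$ for some $Z$. So the image of $\delta$ is the kernel in question.

By density, every class in $\Kt_1(\bA)$ is represented by a morphism $D$ of $\bA$ which is invertible in $\bar\bA$. We rescale it so that $D^*D\ge2$ and write $D^*D-1=b^*b$. Lemma \ref{complete} now shows that $\nu$ is surjective.

It remains to show that $\delta(T)=0$ if and only if $\nu(T)\in N(\bA)$. Suppose that $\delta(T)=0$. Then $P'\oplus Q\cong P\oplus Q$ for a projection $Q$. After adding a complementary projection to $Q$, both sides are isometric to an object $Y$. So $T\oplus\id_Q$ becomes an automorphism of $Y\oplus-Z$ with lower right block $T_{--}$, and $\nu(T)\in N(\bA)$.

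Suppose that $\nu(T)=\nu(T_0)$ for an automorphism $T_0$. Then $\delta(T)=\delta(T\oplus T_0^{-1})$, and this vanishes by Lemma \ref{key}. Naturality is clear from the definitions of $\delta$ and $\nu$.
\end{proof}

\begin{rem}\label{polar}
Let $T$ be an automorphism of $Y\oplus-Z$ over $\bar\bA$, with polar decomposition $T=u|T|$. Then $u|T|^t$ is an automorphism of $Y\oplus-Z$ for all $t\in[0,1]$, the unitary $u$ is of the form $u_+\oplus u_-$, and $\nu(T)=[u_-]$. It follows that $\nu$ is additive under composition of such automorphisms. In particular it is invariant under conjugation over $\bar\bA$.
\end{rem}

\section{Controlled Hilbert spaces}\label{controlled}

\subsection{$X$-controlled Hilbert spaces}

We equip $\Z^d$ with the $\ell^\infty$-metric. Let $X$ be a subset of $\Z^d$.

\begin{ddd}
The objects of the Hilbert category $\bH(X)$ are the Hilbert sums $H=\bigoplus_{x\in X}H_x$ of finite-dimensional Hilbert spaces. Its morphisms are the bounded operators of finite propagation.
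\end{ddd}

We use two subcategories of $\bH(\Z^d)$. The category $\bT_d$ consists of the objects $\ell^2(\Z^d)\otimes\C^n$ and the translation invariant morphisms. It is the category of matrices over $R_d$. The category $\bP(\Z^d)$ consists of the \emph{periodic} objects and morphisms, i.e., those which are invariant under $N\Z^d$ for some $N$. If we collect the sites of a fundamental cube of $N\Z^d$ into one site, then the $N\Z^d$-invariant objects and morphisms are identified with those of $\bT_d$. We call this identification \emph{blocking}.

For $\bT_d$ the next proposition is due to Dritschel \cite{Dr}. His averaging argument does not need translation invariance.

\begin{prop}\label{FR}
The categories $\bH(\Z^d)$ and $\bT_d$ have the Fej\'er--Riesz property.
\end{prop}
\begin{proof}
Let $g\ge\epsilon$ have propagation at most $r$. Write $g=\sum_{|v|\le r}g^{(v)}$, where $g^{(v)}$ collects the entries $g_{xy}$ with $x-y=v$. For $N>r$ put
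$$w_N(v):=\prod_{j=1}^d\Big(1-\frac{|v_j|}N\Big)\ ,\qquad g_N:=\sum_{|v|\le r}w_N(v)^{-1}g^{(v)}\ .$$
The operators $g_N$ are self-adjoint and converge to $g$ in norm. Fix $N$ with $g_N\ge0$. For $a\in\Z^d$ let $p_a$ be the projection onto the sites in $a+\{0,\dots,N-1\}^d$, and put $H'_a:=p_aH$. Define $b:H\to H'$ by
$$(b\xi)_a:=N^{-d/2}(p_ag_Np_a)^{1/2}p_a\xi\ .$$
Two sites $x,y$ with $|x-y|\le r$ lie in exactly $N^dw_N(x-y)$ common cubes. Hence $b^*b=g$. The operator $b$ has propagation less than $N$, and it is translation invariant if $g$ is.
\end{proof}

\subsection{Three coarse homology theories}

Let $\bV(X)$ be the additive category of $X$-controlled finite-dimensional complex vector spaces, as in \cite[Sec.~3.2]{BC}. It differs from $\bH(X)$ only in that morphisms need not be bounded. Its involution is the conjugate transpose.

We write $L_*$ for $L$-theory with decoration $\langle-\infty\rangle$. If the negative $K$-groups of an additive category with involution vanish, then $L_0$ is the Witt group of its idempotent completion. For $\C$ with complex conjugation, $L_*(\C)$ is a Laurent polynomial ring over $\Z$ on a generator of degree $2$. We need the following form of the splitting theorem of Shaneson, Novikov and Ranicki.

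\begin{theorem}[\cite{Ra}]\label{ranicki}
There is a decomposition
$$W(\bT_d)\cong\bigoplus_{I\subseteq\{1,\dots,d\}}L_{-|I|}(\C)\ ,$$
in which the summand with index $I$ is embedded by the product with the symmetric signature of the torus $\T^I$. The map $W(\bT_d)\to L_0(\bV(\Z^d))\cong L_{-d}(\C)$ which forgets translation invariance is the projection onto the summand with index $\{1,\dots,d\}$.
\end{theorem}

Let $d\ge1$, and let $K_n$ denote the non-connective algebraic $K$-groups of the idempotent completion.

\begin{prop}\label{coarse}\mbox{}
\begin{enumerate}
\item We have $K_n(\bH(\Z^d))=0$ for $n\le0$.
\item We have $W(\bH(\Z^d))\cong L_{-d}(\C)$, and $W(\bT_d)\to W(\bH(\Z^d))$ is the projection onto the summand with index $\{1,\dots,d\}$.
\item Every object of $\bH(\Z^d)$ has class zero in $K^+(\bH(\Z^d))$.
\end{enumerate}
\end{prop}
\begin{proof}
We follow the verification of excision and of the vanishing on flasques in \cite[Sec.~3.3]{BC}. Put $X_+:=\{x_d\ge0\}$. Let $\bH_-$ be the full subcategory of $\bH(\Z^d)$ of objects supported in a half-space $\{x_d\le r\}$ for some $r$, and let $\bH_0:=\bH_-\cap\bH(X_+)$.

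Cutting objects along hyperplanes shows that $\bH_-\subseteq\bH(\Z^d)$ and $\bH_0\subseteq\bH(X_+)$ are Karoubi filtrations compatible with the involution. It also shows that $\bH(X_+)/\bH_0\to\bH(\Z^d)/\bH_-$ is an equivalence. Forgetting the last coordinate gives an equivalence $\bH_0\simeq\bH(\Z^{d-1})$.

On $\bH(X_+)$ let $S$ be the functor which forms the sum of the translates by $(0,\dots,0,n)$ for all $n\ge0$. It preserves norms and adjoints, and $\id\oplus S\cong S$ by unitaries of propagation one. Thus $\bH(X_+)$ is flasque, and so is $\bH_-$, using negative translates. Every object of $\bH(\Z^d)$ is a sum of objects from these two subcategories, which proves (3).

Let $E$ be an invariant which sends Karoubi filtrations to fibre sequences and annihilates flasque categories. We get $E(\bH(\Z^d))\simeq\Sigma E(\bH(\Z^{d-1}))$. This applies to $E=\UK$ by \cite[Sec.~2.3]{BC} and to $L$-theory by \cite[Sec.~4]{CP}. In particular $\UK(\bH(\Z^d))\simeq\Sigma^d\UK(\C)$, so $K_n(\bH(\Z^d))\cong K_{n-d}(\C)$. This proves (1).

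The same argument applies to $\bV$, compatibly with the functor $\bH\to\bV$. This functor is an equivalence over a point, so it induces an equivalence in $L$-theory over $\Z^d$. Now (2) follows from (1) and Theorem \ref{ranicki}.
\end{proof}

For topological $K$-theory the analogous statement is classical \cite{HPR}. Let $\chi$ denote the projection onto the sites with $x_d\ge0$. The boundary map is an isomorphism
\begin{equation}\label{boundary}
\partial:\Kt_n(\bH(\Z^d))\xrightarrow{\ \cong\ }\Kt_{n-1}(\bH(\Z^{d-1}))\ .
\end{equation}
Up to a sign, it sends a unitary $u$ to the difference class of the pair $(u\chi u^*,\chi)$. Here $u\chi u^*-\chi$ lies in the closed ideal generated by the operators supported in slabs $\{-r\le x_d<r\}$. Consequently $\Kt_n(\bH(\Z^d))$ is $\Z$ if $n-d$ is even, and zero otherwise.

The group $\Kt_*(\bT_d)=K^*(\T^d)$ is the exterior algebra on the classes $\xi_j:=[z_j]$. We write $\xi_I$ for its basis monomials. By the Toeplitz index theorem, the map to $\Kt_*(\bH(\Z^d))$ sends $\xi_{\{1,\dots,d\}}$ to a generator. It annihilates the other monomials, since each of them is represented by an operator which commutes with the projection onto a coordinate half-space.

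\subsection{The signature}

We write $z_j=e^{i\theta_j}$ and consider the hermitian matrix
$$h:=\begin{pmatrix}\sin\theta_1&\beta\\\beta^*&\sin\theta_2\end{pmatrix}\ ,\qquad\beta:=\tfrac12(1+z_1+z_2-z_1z_2)$$
over $R_2$. A calculation gives $\beta\beta^*=1+\sin\theta_1\sin\theta_2$. So $\det h=-1$, and $h$ is a form.

The zeros of $\beta$ on $\T^2$ are $(i,-i)$ and $(-i,i)$. They are nondegenerate, and $\sin\theta_1-\sin\theta_2$ has opposite signs at them. Hence the normalized traceless part of $h$ is a map $\T^2\to S^2$ of degree $\pm1$. The two eigenline bundles of $h$ therefore have Chern numbers $\pm1$ and $\mp1$, and
$$\sigma(h)=\pm2\xi_1\xi_2\ .$$

For a subset $I$ of $\{1,\dots,d\}$ with $2k$ elements, let $h_I$ be the tensor product of $k$ copies of $h$, taken in consecutive pairs of the variables indexed by $I$. It has rank $2^k$.

\begin{prop}\label{signature}
The forms $h_I$ are a basis of $W(\bT_d)$, and $\sigma(h_I)=\pm2^{|I|/2}\xi_I$. For $d\ge1$ the signature is injective on $W(\bH(\Z^d))$, and for $d=2k$ its image in $\Kt_0(\bH(\Z^d))\cong\Z$ is $2^k\Z$.
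\end{prop}
\begin{proof}
By Theorem \ref{ranicki}, $W(\bT_2)$ is freely generated by the form $1$ and a class $g$ whose signature vanishes at $z_1=z_2=1$. The same vanishing holds for $h$, so $[h]=ng$ for an integer $n$. Since $K_0(R_2)=\Z$, formula \eqref{sig} shows that the coefficient of $\xi_1\xi_2$ in $\sigma(g)$ is even. Hence $n=\pm1$.

The group $L_{-2k}(\C)$ is generated by the $k$-th power of a generator of $L_{-2}(\C)$, and symmetric signatures are multiplicative. So $h_I$ generates the summand with index $I$. The summands with $|I|$ odd vanish. The formula for $\sigma(h_I)$ holds because $\sigma$ is multiplicative for tensor products. The last assertion follows from Proposition \ref{coarse}(2).
\end{proof}

\begin{prop}\label{N}\mbox{}
\begin{enumerate}
\item We have $N(\bH(\Z))=\Z$, and $N(\bH(\Z^{2k+1}))=2^{k-1}\Z$ for $k\ge1$.
\item The group $N(\bT_d)$ is spanned by the classes $\xi_j$ and the classes $2^{k-1}\xi_I$ with $|I|=2k+1\ge3$.
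\end{enumerate}
\end{prop}
\begin{proof}
We first produce the listed classes. The automorphism $\mathrm{diag}(1,z_j)$ gives $\xi_j$. Let $|I|=2k\ge2$ and $j\notin I$. The form $h_I\oplus-h_I$ is isometric to $Z\oplus-Z$ for an object $Z$, and it has the automorphism $T:=z_j\oplus\id$. By Remark \ref{polar} we may calculate $\nu(T)$ using a decomposition of $h_I$ into definite parts over $C(\T^d)$. Together with \eqref{sig} this gives
$$\nu(T)=\xi_j\,\nu_0(h_I)=2^{k-1}\xi_j\pm2^{k-1}\xi_j\xi_I\ .$$
This proves the inclusions $\supseteq$ in (2), and hence in (1).

Now let $k\ge1$, and let $T$ be an automorphism of $Y\oplus-Z$ in $\bH(\Z^{2k+1})$. The idempotent $e:=T\chi T^{-1}$ satisfies $Je=e^*J$. The matrix $e-\chi$ has all its nonzero entries in a slab $S=\{-r\le x_{2k+1}<r\}$. The restriction $e_S$ of $e$ to this slab therefore defines a form $F$ in $\bH(\Z^{2k})$, with $\phi=Je_S$.

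\begin{lem}
We have $\partial\nu(T)=\pm\nu_0(F)$.
\end{lem}
\begin{proof}
Let $T_t:=u|T|^t$ be the path from Remark \ref{polar}, and put $e_t:=T_t\chi T_t^{-1}$. Let $n_t$ be the negative spectral projection of $Je_t+(1-e_t)^*(1-e_t)$, and let $n$ be the projection obtained in the same way from $\chi$. Then $n_t$ depends continuously on $t$ and agrees with $n$ modulo the ideal described after \eqref{boundary}. So the difference class of $(n_t,n)$ is independent of $t$.

For $t=0$ it is the difference class of $(u_-\chi u_-^*,\chi)$ on $Z$, which is $\pm\partial\nu(T)$. For $t=1$ it is $\nu_0(F)$ minus the class of an object of $\bH(\Z^{2k})$. The latter vanishes by Proposition \ref{coarse}(3).
\end{proof}

By Proposition \ref{coarse}(1) the idempotent $e_S$ has class zero. Thus $\sigma(F)=-2\nu_0(F)$, and this lies in $2^k\Z$ by Proposition \ref{signature}. Hence $\nu(T)\in2^{k-1}\Z$, which completes the proof of (1).

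Finally, consider a class in $N(\bT_d)$ and a set $I$ with $|I|=2k+1\ge3$. Setting $z_j=1$ for $j\notin I$ and then forgetting translation invariance extracts the coefficient of $\xi_I$. By (1) this coefficient is divisible by $2^{k-1}$.
\end{proof}

\subsection{Controlled projections}

\begin{theorem}\label{proj}\mbox{}
\begin{enumerate}
\item For $d\ge1$ we have $K^+(\bH(\Z^d))\cong\Z/2^{k-1}$ if $d=2k+1\ge3$, and $K^+(\bH(\Z^d))=0$ otherwise.
\item We have
$$K^+(\bT_d)\cong\Z\oplus\bigoplus_{k\ge1}\ \bigoplus_{|I|=2k+1}(\Z/2^{k-1})\,\xi_I\ ,$$
where the first summand is the rank.
\item For $d\ge1$ the map $K^+(\bT_d)\to K^+(\bH(\Z^d))$ is surjective. For $d=2k+1\ge3$ it is the projection onto the summand with $I=\{1,\dots,d\}$.
\end{enumerate}
\end{theorem}
\begin{proof}
For a projection $P$ we have $\sigma(P)=[P]$, and this class comes from algebraic $K_0$.

In $\bH(\Z^d)$ the group $K_0$ vanishes. Hence $\GW=W$ and $\sigma(P)=0$. By Proposition \ref{signature} the map $K^+\to\GW$ is zero.

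In $\bT_d$ we have $K_0=\Z$. Hence an element of $\GW$ is determined by its rank and its Witt class, and $\sigma(P)$ is the rank of $P$. By Proposition \ref{signature} the kernel of $K^+\to\GW$ is the kernel of the rank.

All three assertions now follow from Theorem \ref{cancel} together with Propositions \ref{FR}, \ref{coarse}(3) and \ref{N}.
\end{proof}

A projection $P$ of rank $n$ over $R_d$ has class $n$ in $K^+(\bT_d)$ if and only if $P\oplus1_m=VV^*$ for some $m$ and some matrix $V$ over $R_d$ with $V^*V=1_{n+m}$. The translates of the columns of $V$ are then a compactly supported orthonormal basis of the range of $P\oplus1_m$. This explains the interpretation of Theorem \ref{introC} given in the introduction.

\begin{ex}\label{dirac}
Let $d=2k+1\ge3$. Choose anticommuting self-adjoint unitaries $\gamma_1,\dots,\gamma_d$ of size $2^k$, and consider the Wilson--Dirac symbol
$$D:=\Big(\sum_{j}\cos\theta_j-2k\Big)+i\sum_j\gamma_j\sin\theta_j\ .$$
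The map $(\sum_j\cos\theta_j-2k,\sin\theta_1,\dots,\sin\theta_d)$ from $\T^d$ to $\mathbb{R}^{d+1}\setminus\{0\}$ has degree $\pm1$, so $[D]=\pm\xi_1\cdots\xi_d$. One calculates that $D^*D=1+b^*b$, where $b$ is the column with entries $2^{-1/2}(1-z_j)(1-z_l)\cdot\id$ for $j<l$.

By Lemma \ref{complete}, the form $\|y\|^2-\|w\|^2$ on the $R_d$-module $\{(y,w)\mid b^*y=D^*w\}$ is isometric to a projection $Q$. Its class generates $K^+(\bH(\Z^d))$. For $d=5$ the projection $Q$ has rank $40$. Its range has no orthonormal basis of vectors with uniformly bounded supports which is indexed by the sites of an object. This remains so if one adds trivial summands and gives up translation invariance.
\end{ex}

Let $d\ge1$.

\begin{kor}\label{perproj}
The kernel of $K^+(\bP(\Z^d))\to K^+(\bH(\Z^d))$ is generated by classes of objects.
\end{kor}
\begin{proof}
After blocking, an element of the kernel comes from $K^+(\bT_d)$. Subtracting classes of objects, we arrange that its rank is zero. By Theorem \ref{proj}(3) it is then a combination of classes $\xi_I$ with $|I|<d$.

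Blocking by a factor $M$ acts on $K^*(\T^1)$ by $1\mapsto M$ and $\xi_1\mapsto\xi_1$. By the K\"unneth formula it multiplies $\xi_I$ by $M^{d-|I|}$. So a further blocking by $M=2^d$ annihilates our element.
\end{proof}

\section{Quantum walks}\label{walks}

\subsection{The index}

We define $\QW^{\per}(\Z^d)$ in the same way as $\QW(\Z^d)$, but require all objects, walks and partitions to be periodic. Lemmas \ref{group}, \ref{index} and \ref{decouple} hold in both settings. In the periodic one, $\bH$ is replaced by $\bP$ and all choices are made periodically.

\begin{lem}\label{group}
Direct sum makes $\QW(\Z^d)$ an abelian group. We have $[UU']=[U]+[U']$ for walks on the same object, and $[VUV^*]=[U]$ for every unitary morphism $V$. Furthermore, $[U]=0$ if and only if $U\oplus\id_Z$ is a circuit for some $Z$.
\end{lem}
\begin{proof}
Let $L$ be a layer whose blocks have diameter at most $s$, and let $V$ have propagation at most $r$. Choose a base point in each block, and colour the block by the class of this point modulo $M\Z^d$, where $M>2(r+s)$. The $r$-neighbourhoods of distinct blocks of the same colour are disjoint. So the part of $L$ of a given colour is conjugated by $V$ into a layer. It follows that unitary morphisms conjugate circuits into circuits.

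Let $\tau$ be the layer which exchanges the two summands of $H\oplus H$. Then
$$U\oplus U^{-1}=(U\oplus\id)\,\tau\,(U\oplus\id)^{-1}\,\tau$$
is a circuit. The assertions are formal consequences of these two facts and of the identity $UU'\oplus\id=(U\oplus U')(U'\oplus U'^{-1})$.
\end{proof}

Let $U$ be a walk on $\Z^d$, where $d\ge1$. The matrix $U\chi U^*-\chi$ has all its nonzero entries in a slab $S=\{-r\le x_d<r\}$. We indicate restriction to $S$ by a subscript, and regard objects over $S$ as objects over $\Z^{d-1}$.

\begin{ddd}
The \emph{index} of $U$ is
$$\ind(U):=[(U\chi U^*)_S]-[\chi_S]\in K^+(\bH(\Z^{d-1}))\ .$$
\end{ddd}

It does not change if $S$ is enlarged.

\begin{lem}\label{index}
The index induces a homomorphism $\QW(\Z^d)\to K^+(\bH(\Z^{d-1}))$.
\end{lem}
\begin{proof}
The index is additive for direct sums. Let $U,U'$ be walks on the same object and put $e:=U'\chi U'^*$. For large $S$ we have $e=e_S+\chi'$ and $\chi=\chi_S+\chi'$, where $\chi'$ projects onto the sites above $S$. Conjugating by $U$ and restricting to a larger slab, we get
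$$\ind(UU')-\ind(U)=[Ue_SU^*]-[U\chi_SU^*]=[e_S]-[\chi_S]=\ind(U')\ .$$
A layer is the product of a walk which commutes with $\chi$ and a walk which is the identity outside a slab. Both factors have index zero.
\end{proof}

\begin{lem}\label{decouple}
Assume that $\ind(U)=0$. After adding the identity of an object to $U$, there is a walk $V$ which is the identity outside a slab and for which $VU$ commutes with $\chi$.
\end{lem}
\begin{proof}
Put $q:=(U\chi U^*)_S$. Then $[q]=[\chi_S]$, and hence $[1-q]=[1-\chi_S]$. So there are objects $Z,Z'$ over $\Z^{d-1}$ and isometries
$$q\oplus Z\cong\chi_S\oplus Z\ ,\qquad(1-q)\oplus Z'\cong(1-\chi_S)\oplus Z'\ .$$
Place $Z$ on the hyperplane $x_d=0$ and $Z'$ on the hyperplane $x_d=-1$. The sum of the two isometries is a unitary on the enlarged slab. Its extension $V$ by the identity satisfies $VU\chi U^*V^*=\chi$.
\end{proof}

\begin{theorem}\label{main}
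For $d\ge1$ the index is an isomorphism $\QW(\Z^d)\cong K^+(\bH(\Z^{d-1}))$. This group is $\Z$ for $d=1$, is $\Z/2^{d/2-2}$ for even $d\ge4$, and vanishes otherwise. Every class contains a translation invariant walk.
\end{theorem}
\begin{proof}
Let $P$ be a projection on an object $H$ over $\Z^{d-1}$. The walk
\begin{equation}\label{pump}
1-P+z_d^{-1}P
\end{equation}
on $H\otimes\ell^2(\Z)$ has index $[P]$. Here $z_d$ denotes the translation by one step in the last direction. So the index is surjective.

Let $U$ be a walk on an object supported in a half-space, and let $S$ be the functor from the proof of Proposition \ref{coarse}. Then $U\oplus S(U)$ is conjugate to $S(U)$ by a unitary morphism, so $[U]=0$. If now $U$ is any walk of index zero, choose $V$ as in Lemma \ref{decouple}. Both $V$ and $VU$ are direct sums of walks supported in half-spaces. Hence $[U]=0$, and the index is injective.

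We have $K^+(\bH(\Z^0))=\Z$. The other groups are given by Theorem \ref{proj}(1) in dimension $d-1$. By Theorem \ref{proj}(3), every class is obtained from translation invariant projections $P$ in \eqref{pump}.
\end{proof}

\subsection{Periodic walks}

The proof of Theorem \ref{main} uses objects of unbounded local dimension. We now show that periodic walks do not need them.

A \emph{shift} is the translation by a vector $v$, acting on a periodic object which is invariant under $v$. Let $\Sh$ be the subgroup of $\QW^{\per}(\Z^d)$ generated by the shifts. The index of a shift is, up to sign, the class of an object of $\bP(\Z^{d-1})$, and all such classes occur. For $d\ge2$, Proposition \ref{coarse}(3) and Theorem \ref{main} therefore imply that shifts vanish in $\QW(\Z^d)$.

\begin{theorem}\label{periodic}
We have $\QW^{\per}(\Z)=\Sh$. For $d\ge2$ the map
$$\QW^{\per}(\Z^d)/\Sh\to\QW(\Z^d)$$
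is an isomorphism.
\end{theorem}
\begin{proof}
Surjectivity is part of Theorem \ref{main}. For the rest we use induction on $d$. We have $\QW^{\per}(\Z^0)=0$, so we may assume that $\QW^{\per}(\Z^{d-1})/\Sh$ is finite, say of order $m$.

For a periodic walk $V$ on $\Z^{d-1}$, let $\St_N(V)$ be the walk on $\Z^d$ with one copy of $V$ on every hyperplane $x_d\in N\Z$. This defines a homomorphism $\QW^{\per}(\Z^{d-1})\to\QW^{\per}(\Z^d)$ which preserves shifts. The walk $\St_N(V)$ is conjugate to $\St_{mN}(V^{\oplus m})$ by a periodic unitary morphism. Hence $[\St_N(V)]\in\Sh$. By Lemma \ref{group} the same holds for every periodic walk which commutes with the projections $\chi_{jN}$ onto $\{x_d\ge jN\}$ for all $j\in\Z$, where $N$ is a period of the walk.

Let $U$ be a periodic walk. If $d\ge2$, assume that it vanishes in $\QW(\Z^d)$. Its index in $K^+(\bP(\Z^{d-1}))$ is then a difference of classes of objects. This is Corollary \ref{perproj} for $d\ge2$, and it is obvious for $d=1$. After adding shifts to $U$ we may assume that this index is zero.

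We apply Lemma \ref{decouple} in the periodic setting. It gives an additional object and a walk $V$, both supported in a slab and periodic in the first $d-1$ directions. Let $N$ be a common period which is more than twice the width of the slab. We repeat the additional object and $V$ with period $N$ in the last direction, and obtain a periodic walk $\tilde V$.

The $j$-th copy of $V$ conjugates $U\chi_{jN}U^*$ into $\chi_{jN}$, and all other copies commute with both of these projections. So $\tilde VU$ commutes with all $\chi_{jN}$. A translate of $\tilde V$ does so as well. By the previous paragraph both $[\tilde VU]$ and $[\tilde V]$ belong to $\Sh$. Hence $[U]\in\Sh$.
\end{proof}

Let $U$ be a paraunitary matrix in $d\ge2$ variables.

\begin{kor}\label{factor}
The matrix $U$ is stably factorable if and only if its class in $\QW(\Z^d)$ vanishes. Consequently, all paraunitary matrices in $d$ variables are stably factorable if and only if $d\le5$ or $d$ is odd.
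\end{kor}
\begin{proof}
After any blocking, a constant unitary is a layer and a delay is a direct sum of shifts. So a stably factorable matrix has class zero.

Conversely, assume that $[U]=0$. By Theorem \ref{periodic} there is a periodic object $Z$ such that $U\oplus\id_Z$ is a product of periodic layers and direct sums of shifts. We block with respect to a common period $N$. A direct sum of shifts becomes the product of a permutation matrix and a delay. For a layer, representatives of the $N\Z^d$-orbits of its blocks form a fundamental domain of $N\Z^d$. Passing from the standard cube to this fundamental domain is conjugation by a delay, and it turns the layer into a constant unitary. This gives the required factorization.

The last assertion follows from Theorem \ref{main}, together with the classical case $d=1$.
\end{proof}

\begin{ex}
Let $Q$ be the projection over $R_5$ from Example \ref{dirac}. Then $U:=1-Q+z_6Q$ is a paraunitary matrix in six variables which is not stably factorable. The matrix $U\oplus U$ is stably factorable.
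\end{ex}

\begin{thebibliography}{GNVW}
\bibitem[BC]{BC} U.~Bunke and D.-C.~Cisinski, \emph{A universal coarse $K$-theory}, arXiv preprint, May 2017.
\bibitem[CGW]{CGW} C.~Cedzich, T.~Geib and R.~F.~Werner, \emph{An algorithm to factorize quantum walks into shift and coin operations}, Lett. Math. Phys. 112 (2022).
\bibitem[CP]{CP} G.~Carlsson and E.~K.~Pedersen, \emph{Controlled algebra and the Novikov conjectures for $K$- and $L$-theory}, Topology 34 (1995).
\bibitem[Dr]{Dr} M.~A.~Dritschel, \emph{On factorization of trigonometric polynomials}, Integral Equations Operator Theory 49 (2004).
\bibitem[FHH]{FHH} M.~Freedman, J.~Haah and M.~B.~Hastings, \emph{The group structure of quantum cellular automata}, Comm. Math. Phys. 389 (2022).
\bibitem[GM]{GM} I.~M.~Gelfand and A.~S.~Mi\v{s}\v{c}enko, \emph{Quadratic forms over commutative group rings and the $K$-theory}, Funct. Anal. Appl. 3 (1969).
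\bibitem[GNVW]{GNVW} D.~Gross, V.~Nesme, H.~Vogts and R.~F.~Werner, \emph{Index theory of one dimensional quantum walks and cellular automata}, Comm. Math. Phys. 310 (2012).
\bibitem[Ha]{Ha} J.~Haah, \emph{Topological phases of unitary dynamics: classification in Clifford category}, preprint, 2022.
\bibitem[HPR]{HPR} N.~Higson, E.~K.~Pedersen and J.~Roe, \emph{$C^*$-algebras and controlled topology}, $K$-Theory 11 (1997).
\bibitem[JY]{JY} M.~Ji and B.~Yang, \emph{Quantum cellular automata: the group, the space, and the spectrum}, preprint, 2026.
\bibitem[Ki]{Ki} A.~Kitaev, \emph{Anyons in an exactly solved model and beyond}, Ann. Physics 321 (2006), Appendix C.
\bibitem[LN]{LN} M.~Land and T.~Nikolaus, \emph{On the relation between $K$- and $L$-theory of $C^*$-algebras}, Math. Ann. 371 (2018).
\bibitem[Lu]{Lu} G.~Lusztig, \emph{Novikov's higher signature and families of elliptic operators}, J. Differential Geom. 7 (1972).
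\bibitem[Lud]{Lud} M.~Ludewig, \emph{Quantum cellular automata are a coarse homology theory}, preprint, 2026.
\bibitem[Pe]{Pe} E.~K.~Pedersen, \emph{On the $K_{-i}$ functors}, J. Algebra 90 (1984).
\bibitem[Ra]{Ra} A.~Ranicki, \emph{Lower $K$- and $L$-theory}, London Math. Soc. Lecture Note Ser. 178, Cambridge University Press, 1992.
\bibitem[Re]{Re} N.~Read, \emph{Compactly supported Wannier functions and algebraic $K$-theory}, Phys. Rev. B 95 (2017).
\bibitem[SHR]{SHR} P.~Sathe, F.~Harper and R.~Roy, \emph{Compactly supported Wannier functions and strictly local projectors}, J. Phys. A 54 (2021).
\bibitem[Va]{Va} P.~P.~Vaidyanathan, \emph{Multirate systems and filter banks}, Prentice Hall, 1993.
\bibitem[VL]{VL} S.~Venkataraman and B.~C.~Levy, \emph{State space representations of 2-D FIR lossless transfer matrices}, IEEE Trans. Circuits Systems II 41 (1994).
\bibitem[Ya]{Ya} B.~Yang, \emph{Categorifying Clifford QCA}, preprint, 2025.
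\end{thebibliography}

\end{document}
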